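# Planar invasion percolation is not conformally invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider invasion percolation on the triangular lattice, stopped when it leaves a domain. We prove that no scaling limit of this process is conformally invariant, which confirms a conjecture of Garban, Pete and Schramm (Ann. Probab. 46: 3501–3557, 2018). In fact, no nonlinear conformal map can be a symmetry together with the rotations and dilations. The reason is that the invasion escapes from a wedge with an exponent strictly larger than that of Brownian motion. Using a martingale over scales, we also construct a Jordan domain in which the exit law is singular with respect to harmonic measure.

**Keywords:** invasion percolation; conformal invariance; near-critical percolation; arm events; martingale; harmonic measure.

**AMS MSC:** 60K35; 82B43.

## 1 Introduction

Invasion percolation [17] is a growth model without a parameter. A lattice is given independent random labels, and a cluster grows from the origin by always taking the lowest label on its boundary. The process drives itself to the critical point of Bernoulli percolation [2], and in the plane it shares many features with a large critical cluster [3].

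Critical site percolation on the triangular lattice is conformally invariant in the scaling limit [15]. Garban, Pete and Schramm [7] proved that the invasion tree on this lattice has a scaling limit, which is invariant under rotations and dilations. They conjectured that this limit is not conformally invariant [7, Conjecture 8.1(ii)]. In this paper we prove the conjecture.

The earlier evidence was indirect. Wilson's simulations [18] indicate that the closely related minimal spanning tree is not conformally invariant. A conformal map makes the near-critical parameter vary in space [6], and [4] explains why this suggests non-invariance without proving it. Two singularity results are known. Near-critical interfaces are singular with respect to critical ones [13], and the lattice invasion cluster is singular with respect to the incipient infinite cluster [3]. Neither compares the invasion with its own conformal images.

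We use the model of [7]. Let $\delta\mathbb T$ be the triangular lattice with mesh $\delta$, and give its sites independent labels $V(x)$, uniform on $[0,1]$. The edge $xy$ receives the label $(V(x)\vee V(y),\,V(x)\wedge V(y))$, and edges are ordered lexicographically. The invasion starts from the site $0$. At each step it adds the lowest edge that joins an invaded site to a new one.

Given a bounded open set $D\ni0$, stop the process when it first invades a site outside $D$. Denote

- this **exit point** by $X_\delta(D)$,
- the set of invaded sites by $I_\delta(D)$,
- the path from $0$ to $X_\delta(D)$ in the invasion tree by $\Gamma_\delta(D)$.

Let $Y_\delta(D)$ stand for any one of $\{X_\delta(D)\}$, $\Gamma_\delta(D)$ and $I_\delta(D)$, viewed as a random compact set with the Hausdorff metric.

Fix a sequence of meshes tending to $0$. Let $\varphi$ be a conformal map on a neighbourhood $U$ of $0$, with $\varphi(0)=0$. We call $\varphi$ a **symmetry** if the following holds for every Jordan domain $D$ with $0\in D$ and $\overline D\subset U$: the Prokhorov distance between the laws of $\varphi(Y_\delta(D))$ and $Y_\delta(\varphi(D))$ tends to $0$ along the sequence. If the stopped trees had a conformally invariant scaling limit, every such $\varphi$ would be a symmetry for $Y=I$.

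Our main result holds for each of the three choices of $Y$ and for every sequence of meshes.

**Theorem 1.1.** *If the maps $z\mapsto az$, $a\in\mathbb C\setminus\{0\}$, are symmetries, then there are no other symmetries. In particular, no scaling limit of invasion percolation is conformally invariant, or even invariant under the Möbius maps that fix the starting point.*

The proof rests on the following estimate. Write $B(x,r)$ for the disc with centre $x$ and radius $r$, and put
$$\Omega_k:=\{z\in\mathbb C:\operatorname{Re}z^k>-2\}.$$
Thus $\Omega_1$ is a half-plane, and $\Omega_k$ has $k$ ends, each asymptotic to a wedge of angle $\pi/k$. Brownian motion reaches distance $R$ before leaving $\Omega_k$ with probability of order $R^{-k}$.

**Theorem 1.2.** *For every $k\ge1$ there are $c,C>0$ such that, for all bounded open sets $D$ with $0\in D\subset\Omega_k$ and all $R\ge1$,*
$$\limsup_{\delta\to0}P\big(I_\delta(D)\not\subset B(0,R)\big)\le CR^{-k-c}.$$

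In a rough domain this discrepancy can accumulate over the scales.

**Theorem 1.3.** *For every sequence of meshes tending to $0$, there are a subsequence and a Jordan domain $D\ni 0$ with the following property. Along the subsequence, $X_\delta(D)$ converges in law to a measure that is singular with respect to the harmonic measure of $D$ seen from $0$.*

**Remark 1.4.** Rotation invariance makes the exit law of the unit disc uniform. Conformal invariance would therefore make the exit law of every Jordan domain equal to harmonic measure. By Theorem 1.3, the exit law and its conformal image can even be mutually singular. Theorem 1.2 shows that the limiting exit law of a half-plane has a finite moment of some order greater than one, whereas harmonic measure is the Cauchy law.

**Remark 1.5.** As for Brownian motion, we understand conformal invariance to concern the process stopped on leaving a domain. We do not study the reversibility of the unstopped tree under $z\mapsto1/z$. For a given smooth nonlinear map we prove that the two laws differ in some domain; we do not prove that they are singular.

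*Idea of the proof.* For Theorem 1.3 we borrow the martingale over scales from a scheme that Yao [19], building on Kesten and Zhang [9], used for winding angles. There one conditions on an arm event and reveals monochromatic paths, called faces, in a Markovian way. A global quantity then splits into contributions from successive scales, which can be handled by a martingale.

The proof of Theorem 1.2 also conditions on arms. An invasion that passes through a long sector must be kept away from the sides by two closed arms. These arms already cost the Brownian exponent. We take the two outermost closed arms as faces, so that the region between them is unexplored. At a positive fraction of the scales, this region has an independent chance to contain a barrier that the invasion cannot pass. This gives the extra power in Theorem 1.2. For Theorem 1.3 we attach wedge-shaped cavities to a domain at infinitely many scales, and count the scales at which the process reaches the far end of a cavity. The exit times of the successive domains give a martingale decomposition of this count. Its drift is smaller for the invasion than for Brownian motion.

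Our results have a direct consequence for the wired minimal spanning tree of $D$. This is the minimal spanning tree of the graph obtained from $\delta\mathbb T$ by identifying all sites outside $D$. For the wired uniform spanning tree, the branch from $0$ to the boundary has a conformally invariant limit [10].

**Corollary 1.6.** *The branch from $0$ to the boundary in the wired minimal spanning tree has no conformally invariant scaling limit. The same is true of its endpoint.*

The letters $c$ and $C$ denote positive constants whose values may differ between occurrences. We usually omit the subscript $\delta$.

## 2 Preliminary results

Let $\alpha_4(\delta,s)$ be the critical probability of four alternating arms from a site to distance $s$, and put $r(\delta):=\delta^2/\alpha_4(\delta,1)$. The **level** of a site is
$$\lambda(x):=\frac{V(x)-1/2}{r(\delta)}.$$
A site is **$t$-open** if $\lambda(x)\le t$ and **$t$-closed** otherwise. The law of the levels is invariant under $\lambda\mapsto-\lambda$. We write
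$$\overline P:=\limsup_{\delta\to0}P,$$
where all levels and geometric data are fixed before the limit is taken.

A **sector** with angle $\theta$ and radii $a<b$ is a set of the form
$$\{x+\rho e^{i\alpha}:a\le\rho<b,\ |\alpha-\alpha_0|<\theta/2\}.$$
Its two straight boundary segments are its **sides**. A **crossing** is a path of sites in the sector from the inner arc to the outer arc. A **crosscut** is a path in the sector from one side to the other.

We use the following known facts. The near-critical scaling limit is invariant under translations and rotations, and a dilation by $s$ multiplies levels by $s^{-3/4}$ [5, 6]. Hence the bounds in Facts 1–4 that mention a scale $s$ do not depend on $s$, on position or on orientation.

1. **Circuits in the window** [8, 12]. For each $\Lambda$ there is $c(\Lambda)>0$ such that, for an annulus with radii $s$ and $2s$,
$$\overline P(\text{it contains no }\Lambda s^{-3/4}\text{-closed circuit})\le1-c(\Lambda).$$
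Consequently, for fixed $t$ and $\rho$, a $t$-open path from $B(x,\varepsilon)$ to distance $\rho$ has $\overline P$ at most $C\varepsilon^c$. With $\varepsilon=\delta$, its probability tends to $0$.

2. **The ends of the window** [8, 12]. Fix a bounded set and $\eta>0$. The event that a $\Lambda$-closed path of diameter at least $\eta$ meets the set has $\overline P\to0$ as $\Lambda\to\infty$. The same holds for $(-\Lambda)$-open paths. In particular, the annulus above contains a $\Lambda s^{-3/4}$-open circuit, except on an event with $\overline P\le\varepsilon(\Lambda)$, where $\varepsilon(\Lambda)\to0$.

3. **Continuity in the level** [8, 6]. Consider a sector of fixed shape and outer radius $s$. The event that it has a $\kappa s^{-3/4}$-open crossing but no $(-\kappa s^{-3/4})$-open crossing has $\overline P\to0$ as $\kappa\to0$.

4. **Two arms in a sector** [15, 16]. Consider a sector with angle $\theta$ and radii $s$ and $Rs$. The event that it has both a $0$-open and a $0$-closed crossing has $\overline P=R^{-\pi/\theta+o(1)}$ as $R\to\infty$. This is the half-plane two-arm exponent $1$, transported by conformal invariance.

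5. **Stability of four arms** ([7, Section 1.3]; see also [3, 6]). Fix $t<t'$ and $\rho>0$. The probability of four disjoint arms from the neighbours of a site to distance $\rho$, alternately $t'$-open and $t$-closed, is at most $C\alpha_4(\delta,1)$.

The first lemma is the minimax property of the invasion path.

**Lemma 2.1.** *Let $y\in\Gamma(D)$. If a $t$-open path joins $y$ to a site outside $D$, then $\Gamma(D)$ is $t$-open from $y$ onwards.*

*Proof.* From the time $y$ is invaded until the exit from $D$, the given path always contains an edge from an invaded site to a new one. Both endpoints of this edge are $t$-open. So every edge added during this period has $t$-open endpoints. These edges include all edges of $\Gamma(D)$ after $y$. ∎

We need a form of Reimer's inequality in which the two certificates may overlap.

**Lemma 2.2.** *Let $E$ be an event depending on finitely many levels, and let $\mathcal A$ be a finite family of paths. Let $E^*$ be the event that some $\alpha\in\mathcal A$ is $t$-open, and that $E$ holds and continues to hold when the levels on $\alpha$ are raised arbitrarily. Then*
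$$P(E^*)\le P(E)\,P(\text{some }\alpha\in\mathcal A\text{ is }t\text{-open}).$$

*Proof.* Generate $\lambda(x)$ from three independent variables: a bit $b_x$ with the law of $1\{\lambda(x)>t\}$, a variable $\lambda'_x$ with the conditional law given $\lambda(x)\le t$, and a variable $\lambda''_x$ with the conditional law given $\lambda(x)>t$. Set $\lambda(x)=\lambda'_x$ if $b_x=0$, and $\lambda(x)=\lambda''_x$ otherwise.

Condition on $\lambda'$ and $\lambda''$. On $E^*$, the bits on $\alpha$ certify that $\alpha$ is $t$-open, and the remaining bits certify $E$. Apply Reimer's inequality [14] to the bits and integrate. The probability that some path is $t$-open does not depend on $\lambda'$ or $\lambda''$. ∎

For a compact set $F$, let $K_t(F)$ be the set of sites joined by a $t$-open path to a site within distance $\delta$ of $F$. The next lemma says that the invasion path does not graze this set.

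**Lemma 2.3.** *Fix $D$, a compact set $F\not\ni0$, a level $t$ and $\rho>0$. Let $y$ be the first site of $\Gamma(D)$ that lies in or is adjacent to $K:=K_t(F)$, if there is one. With probability tending to $1$, the following holds. If $\operatorname{dist}(y,F)\ge\rho$ and $\Gamma(D)$ leaves $B(y,\rho)$ after $y$, then it meets $K$ before doing so.*

*Proof.* Fix $\varepsilon>0$. By Fact 1, choose $\rho'<\rho/2$ such that $B(0,3\rho')\subset D$ and $\overline P(K\text{ meets }B(0,3\rho'))\le\varepsilon$.

By Fact 2, choose $t'>t$ such that the following holds except on an event with $\overline P\le\varepsilon$. A $t'$-open circuit surrounds $0$ inside $B(0,\rho')$, and a $t'$-open path joins this circuit to the complement of $D$. Lemma 2.1 then gives:
$$\Gamma(D)\text{ is }t'\text{-open from its first exit of }B(0,\rho')\text{ onwards, and indeed from its first visit to the circuit.}\tag{2.1}$$

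Suppose that neither exceptional event occurs and that the conclusion fails. Then $|y|>2\rho'$ and $t<\lambda(y)\le t'$. Moreover, three disjoint $t'$-open paths lead from neighbours of $y$ to distance $\rho'$:

- a path $\alpha_1$ in $K$;
- the path $\alpha_2$ obtained by following $\Gamma(D)$ backwards from $y$;
- the path $\alpha_3$ obtained by following $\Gamma(D)$ forwards from $y$.

Let $Z$ be the set of sites that are adjacent to $K$ but not in $K$. These sites are $t$-closed. By the choice of $y$, the path $\alpha_2$ avoids $K\cup Z$. Every path from $\alpha_1$ to $\alpha_2$ must pass through $Z$. By duality, each of the two regions of $B(y,\rho')\setminus\{y\}$ between $\alpha_1$ and $\alpha_2$ contains a path in $Z$ from a neighbour of $y$ to distance $\rho'$.

Thus the four-arm event of Fact 5 occurs at $y$. It persists when the levels on $\alpha_3$ are raised, because $\alpha_3$ is disjoint from the two open arms $\alpha_1$ and $\alpha_2$. By Lemma 2.2 and Facts 1 and 5, this situation has probability $o(\alpha_4(\delta,1))$ at a given site. It is independent of the event $t<\lambda(y)\le t'$, which has probability $O(r(\delta))$. Summing over the $O(\delta^{-2})$ sites of $D$ gives $o(1)$. Finally, let $\varepsilon\to0$. ∎

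We now introduce the faces. Let $S$ be a sector with radii $s$ and $2^\ell s$, where $\ell$ is even. Divide it into **shells** $S_0,\dots,S_{\ell-1}$, where $S_i$ has radii $2^is$ and $2^{i+1}s$. Given $\Lambda>0$, put
$$t_i:=\Lambda(2^is)^{-3/4}.$$

For a level $t$, let $E^-$ be the smallest set of sites of $S$ that contains the sites within distance $\delta$ of the first side and contains all neighbours in $S$ of its $t$-open members. Define $E^+$ in the same way from the second side. Each of these sets is found by an exploration that reveals only the levels of its own sites.

Let $\mathcal B(S,t)$ be the event that $S$ has a crossing $\gamma$ with the following two properties:

- **(B1)** $\gamma$ avoids $E^-\cup E^+$;
- **(B2)** for every even $i$ such that $S_i$ has a $t_i$-open crosscut, $\gamma$ contains a $t_i$-open crossing of $S_{i+1}$.

This event depends only on the levels in $S$.

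**Lemma 2.4.** *Let $\theta_0>0$. There are $\Lambda,c>0$ such that, for every $\theta\in[\theta_0,3\pi/2]$, one can choose $\ell$ and $\kappa>0$ with the following property. If $S$ has angle $\theta$ and $-\kappa(2^\ell s)^{-3/4}\le t\le0$, then*
$$\overline P(\mathcal B(S,t))\le2^{-\ell(\pi/\theta+c)}.$$

*Proof.* Let $A$ be the event that some crossing avoids $E^-\cup E^+$. Let $N$ be the number of even $i$ for which $S_i$ has a $t_i$-open crosscut. By Fact 2 and independence, we can fix $\Lambda$, depending only on $\theta_0$, so that for all even $\ell$
$$\overline P(N<\ell/4)\le2^{\ell/2}\varepsilon(\Lambda)^{\ell/4}\le2^{-\ell(\pi/\theta_0+2)}.\tag{2.2}$$

Condition on $E^-\cup E^+$, on its levels, and on all levels in the even shells. This determines $A$ and $N$. The unexplored levels in the odd shells are still independent and have their original law. By Fact 1, the conditional probability that the unexplored part of $S_{i+1}$ contains a $t_i$-open crossing is at most $1-c(2\Lambda)+o(1)$. These events are conditionally independent for different even $i$.

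Choose $c\in(0,1/2]$ with $(1-c(2\Lambda))^{1/4}\le2^{-4c}$. Then (2.2) gives
$$\overline P(\mathcal B(S,t))\le2^{-\ell(\pi/\theta_0+2)}+2^{-4c\ell}\,\overline P(A).\tag{2.3}$$

It remains to bound $\overline P(A)$, which we do by colour switching [1]. On $A$, a crossing separates $E^-$ from $E^+$. Every crosscut then contains a $t$-closed site of $E^-$, so by duality these sites contain a crossing. The same holds for $E^+$. These two disjoint $t$-closed crossings are the faces.

Explore $E^-$ alone, and replace $\lambda$ by $-\lambda$ on all other sites of $S$. This preserves the law of the levels. It keeps the first face and turns the second into a $(-t)$-open crossing. Therefore
$$P(A)\le P(S\text{ has a }t\text{-closed crossing and a }(-t)\text{-open crossing}).$$
Take $\ell$ large, using Fact 4, and then $\kappa$ small, using Fact 3. We obtain $\overline P(A)\le2^{-\ell(\pi/\theta-c)}$. For large $\ell$, inserting this in (2.3) proves the lemma. ∎

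## 3 Proofs of the theorems

We first show that passing through a sector forces an unlikely local event.

**Proposition 3.1.** *Let $\theta_0>0$. There is $c>0$ such that, for each $\theta\in[\theta_0,3\pi/2]$, the following holds with some $C=C(\theta)$. To every sector $S$ with angle $\theta$ and radii $r$ and $Rr$, one can attach an event $\mathcal P(S)$, depending only on the levels in $S$, such that*
$$\overline P(\mathcal P(S))\le CR^{-\pi/\theta-c}.\tag{3.1}$$
*Moreover, if $D$ is at positive distance from the sides of $S$, then*
$$\overline P\big(\Gamma(D)\text{ crosses }S\text{ from the inner to the outer arc, and }\mathcal P(S)\text{ fails}\big)=0.\tag{3.2}$$

*Proof.* For bounded $R$, take $\mathcal P(S)$ to be the sure event. Let $R$ be large. Take $\Lambda,\ell,\kappa$ from Lemma 2.4, and write $c_0$ for the constant $c$ of that lemma. Choose $\eta>0$ with
$$(1-\eta)(\pi/\theta+c_0)\ge\pi/\theta+c_0/2.$$
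Put $r_*:=R^{1-\eta}r$, and call the part of $S$ beyond radius $r_*$ the top zone.

Let $t:=-\Lambda'r_*^{-3/4}$. The top zone contains at least $\eta\log_2R-1$ disjoint shells. By Fact 2 and the symmetry $\lambda\mapsto-\lambda$, each of them has a $t$-closed crosscut except on an event with $\overline P\le\varepsilon(\Lambda')$. For a large constant $\Lambda'$, the event
$$G:=\{\text{the top zone has a }t\text{-closed crosscut}\}$$
therefore satisfies $\overline P(G^c)\le CR^{-\pi/\theta-1}$.

Let $M:=\max\{4,(\Lambda'/\kappa)^{4/3}\}$. Between the radii $r$ and $r_*/M$, place as many consecutive sectors $S^1,\dots,S^m$ of ratio $2^\ell$ as possible. Lemma 2.4 applies to each of them at the level $t$. Define
$$\mathcal P(S):=G^c\cup\bigcap_{j\le m}\mathcal B(S^j,t).$$
The events in the intersection are independent, and $2^{\ell m}\ge cR^{1-\eta}$. This proves (3.1) with $c=c_0/2$.

To prove (3.2), suppose that $G$ occurs and that $\Gamma(D)$ contains an outward crossing $\gamma$ of $S$. Let $F$ be the union of the sides of $S$, and let $K:=K_t(F)$. Denote by $y_1$ and $y_2$ the first sites at which $\gamma$ reaches the radii $r_*/2$ and $r_*$.

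The path $\gamma$ meets a $t$-closed site at or after $y_2$. For small $\delta$, the sites within distance $\delta$ of $F$ lie outside $D$. So Lemma 2.1 shows that $\Gamma(D)$ avoids $K$ up to $y_2$.

Apply Lemma 2.3 with $\rho<\min\{\operatorname{dist}(D,F),r_*/4\}$. With probability tending to $1$, no site of $\Gamma(D)$ up to $y_1$ is adjacent to $K$. The part of $\gamma$ before $y_1$ contains an outward crossing of each $S^j$, and this crossing then satisfies (B1).

It also satisfies (B2). Indeed, suppose that a shell has a $t_i$-open crosscut. The crossing meets it before traversing the next shell, and the crosscut leads out of $D$. By Lemma 2.1, the rest of $\Gamma(D)$ is $t_i$-open. Hence all the events $\mathcal B(S^j,t)$ occur. ∎

*Proof of Theorem 1.2.* Take $c$ from Proposition 3.1 with $\theta_0=\pi/k$. Choose $\theta\in(\pi/k,\,3\pi/(2k))$ with $\pi/\theta+c\ge k+c/2$.

Choose $r$ so large that $\Omega_k\setminus B(0,r/2)$ lies in $k$ wedges of angle $(\theta+\pi/k)/2$ around the directions $e^{2\pi ij/k}$. We may assume $R>4r$. Consider the $k$ sectors centred at $0$ with these directions, angle $\theta$, and radii $r$ and $R/2$. Their sides are at positive distance from $\Omega_k$.

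If $I(D)\not\subset B(0,R)$, then the invasion leaves $D':=D\cap B(0,R)$ at a site outside $B(0,R)$. So $\Gamma(D')$ crosses one of the sectors outwards. The theorem follows from (3.1) and (3.2). ∎

The next proof approximates a flow by iterating maps close to the identity. This is a standard device for groups of conformal germs; see, for example, [11].

*Proof of Theorem 1.1.* A composition of symmetries is a symmetry wherever it is defined. Suppose that the linear maps are symmetries, and that there is also a nonlinear symmetry. Composing it with a linear map, we obtain a symmetry
$$\varphi(z)=z+az^{k+1}+O(z^{k+2}),\qquad a\ne0,\ k\ge1.$$

Fix $\tau\in(0,1)$. For $N\ge1$, choose $s\in\mathbb C$ with $as^k=\tau/(kN)$. The symmetry $\varphi_N(z):=\varphi(sz)/s$ satisfies
$$\varphi_N(z)=z+\frac{\tau}{kN}z^{k+1}+O(N^{-1-1/k})$$
uniformly on compact sets. This is an Euler scheme for the equation $\dot z=z^{k+1}/k$. Consequently, the $N$-fold iterate $\Psi_N$ of $\varphi_N$ converges, uniformly on a neighbourhood of the closed unit disc $\overline{\mathbb D}$, to
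$$\psi_\tau(z):=z(1-\tau z^k)^{-1/k}.$$
For large $N$, the map $\Psi_N$ is a symmetry on a neighbourhood of $\overline{\mathbb D}$.

Now take $\tau=1-\varepsilon$ with $\varepsilon$ small. The map $w\mapsto w/(1-\tau w)$ sends $\overline{\mathbb D}$ into $\{\operatorname{Re}w>-1\}$. Also, for $z\in\overline{\mathbb D}$ with $|z-1|\le\varepsilon$, we have $|1-\tau z^k|\le(k+1)\varepsilon$. Hence, for large $N$, the Jordan domain $D:=\Psi_N(\mathbb D)$ lies in $\Omega_k$, and
$$|\Psi_N|\ge2R\quad\text{on }\overline{\mathbb D}\cap B(1,\varepsilon),\qquad R:=c_1\varepsilon^{-1/k},\tag{3.3}$$
where $c_1>0$ depends only on $k$.

The set $Y(\mathbb D)$ contains a point within distance $\delta$ of the unit circle. Cover the circle by $O(1/\varepsilon)$ discs of radius $\varepsilon/2$ centred on it, with some overlap. Along a subsequence, one of these discs is met by $Y(\mathbb D)$ with probability at least $c\varepsilon$.

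Rotate the centre of this disc to $1$ and then apply $\Psi_N$. The composed map is a symmetry, so (3.3) gives
$$\overline P\big(Y(D)\not\subset B(0,R)\big)\ge c\varepsilon\ge c'R^{-k}.$$
Since $Y(D)\subset I(D)$, this contradicts Theorem 1.2 when $\varepsilon$ is small. ∎

For Theorem 1.3 we need the exit point to be stable when the domain is slightly enlarged. For a simple polygon $Q\ni0$ and small $\varepsilon$, let $Q^\varepsilon$ be the polygon obtained by moving each side of $Q$ outwards by $\varepsilon$.

**Lemma 3.2.** *For every $\eta>0$,*
$$\lim_{\varepsilon\to0}\overline P\big(|X(D)-X(Q)|>\eta\text{ for some open }D\text{ with }Q\subset D\subset Q^\varepsilon\big)=0.$$

*Proof.* Each choice below excludes an event whose $\overline P$ is arbitrarily small, uniformly in small $\varepsilon$.

By Fact 2, choose $t<0$ so that all $t$-open clusters meeting a fixed neighbourhood of $\overline Q$ have diameter less than $\eta$. Put $F:=\partial Q^{2\varepsilon}$ and $K:=K_t(F)$.

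We first show that $\Gamma(Q)$ meets $K$ with high probability. Choose a small $\rho'$ and a level $t'>0$ so that (2.1) holds for $\Gamma(Q)$. By Fact 1, choose $\rho_0$ so that $\Gamma(Q)$ stays at distance at least $\rho_0$ from the corners of $Q$. Let $y$ be as in Lemma 2.3. Let $\Gamma^0$ be the part of $\Gamma(Q)$ strictly before $y$, or all of $\Gamma(Q)$ if $y$ does not exist.

Suppose that $\Gamma^0$ comes within distance $\rho$ of $F$. Then it crosses a sector of angle $\pi$ whose sides lie on $F$. We can take this sector to be centred at a point of a fixed $\rho$-net of $F$, with radii $3\rho$ and $\rho_1$. Here $\rho_1>0$ is a constant that does not depend on $\rho$ or $\varepsilon$.

Take $\rho_1$ so small that $t\ge-\kappa\rho_1^{-3/4}$ and $t'\le\Lambda\rho_1^{-3/4}$, with $\kappa$ and $\Lambda$ from Lemma 2.4. Divide the sector into consecutive sectors $S^j$ of ratio $2^\ell$. In each of them, $\Gamma^0$ provides a crossing that satisfies (B1), because it avoids $K$ and the neighbours of $K$. The crossing also satisfies (B2), because it is $t'$-open.

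By Lemma 2.4 and independence, this has $\overline P\le C\rho^{1+c}$ for each point of the net. Summing over the $O(1/\rho)$ points gives $C\rho^c$. So, for small $\rho$, we may assume that $\Gamma^0$ stays at distance at least $\rho$ from $F$.

For $\varepsilon<\rho/10$, the endpoint of $\Gamma(Q)$ is within distance $\rho/4$ of $F$. Therefore $y$ exists, $\operatorname{dist}(y,F)\ge\rho/2$, and $\Gamma(Q)$ later leaves $B(y,\rho/2)$. By Lemma 2.3, $\Gamma(Q)$ contains a site $z\in K$ with probability tending to $1$ on the events retained.

Call an edge $t$-open if both its endpoints are. From the time $z$ is invaded until the exit from $Q^\varepsilon$, a $t$-open edge is always available, so only $t$-open edges are added. An edge that is not $t$-open is added only when no $t$-open edge is available. Hence the invasion completes one $t$-open cluster before entering another.

It follows that all sites invaded during this period lie in the $t$-open cluster of $z$. They include $X(Q)$ and every $X(D)$ in the statement. This cluster has diameter less than $\eta$. ∎

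*Proof of Theorem 1.3.* We construct a random increasing sequence of polygons $D_n$, independent of the labels, and put $D:=\bigcup_nD_n$. The construction uses a large integer $H$ and a rapidly decreasing deterministic sequence $w_n$. Let $D_0$ be a square centred at $0$.

**Construction.** Given $D_{n-1}$, tile each of its sides, starting from an endpoint, by cells of length $w_n$. Group the cells into intervals of $30H$ consecutive cells, using a phase that is uniform among the $30H$ possibilities. Discard incomplete intervals and those within distance $\sqrt{w_n}$ of a corner.

In each remaining interval $J$, independently, choose a *central cell* uniformly among the $10H$ middle cells. The central cell and its two neighbours form the *mouth*. Attach to the outside of $D_{n-1}$ a trapezoid with the mouth as its short base, with height $Hw_n$, and with legs that spread at $45^\circ$. We call this trapezoid a *cavity*. Adding all the cavities to $D_{n-1}$ gives $D_n$. Let $F_n$ be the union of the long bases of these cavities.

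There are finitely many possibilities for each $D_n$. We can therefore choose the $w_n$ to decrease so fast that the following hold for all of them.

- (a) Each $D_n$ is a simple polygon, and $D$ is a Jordan domain.
- (b) $\overline P(|X(D)-X(D_n)|\ge w_n)\le2^{-n}$, uniformly in the later choices. This uses Lemma 3.2.
- (c) The bound in (b) also holds for the exit points of Brownian motion started at $0$.
- (d) The points within distance $2\sqrt{w_n}$ of a corner of $D_{n-1}$ have harmonic measure at most $2^{-n}$ in $D_{n-1}$.

**Brownian motion.** Let $\xi'_n$ be the indicator that Brownian motion leaves $D_n$ through $F_n$. Condition on $D_{n-1}$ and on the path up to its exit from $D_{n-1}$.

Unless the exit point lies in the set described in (d), it belongs to a central cell with conditional probability $1/(30H)$. From a central cell, Brownian motion reaches the long base of the cavity before leaving $D_n$ with probability at least $cH^{-2}$, since the cavity opens at angle $\pi/2$. So, except on an event of probability at most $2^{-n}$, the conditional mean of $\xi'_n$ is at least
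$$b:=c_2H^{-3},\tag{3.4}$$
where $c_2>0$ is absolute.

**The invasion.** Let $\mathcal F_n$ be generated by the choices defining $D_1,\dots,D_n$ and by the invasion up to its exit from $D_n$, including the labels it has examined. Let
$$\xi_n:=1\{\operatorname{dist}(X(D_n),F_n)<2w_n\}.$$

Fix $\theta>\pi/2$ so close to $\pi/2$ that the exponent in (3.1), with $\theta_0=\pi/2$, exceeds $2$. For each interval $J$, let $S_J$ be the sector with angle $\theta$ and radii $r_0w_n$ and $Hw_n/2$, centred at the midpoint of the mouth and pointing outwards. For a large constant $r_0$, independent of $H$, the sides of $S_J$ are at positive distance from $D_n$. By (3.1), for small $\delta$,
$$P(\mathcal P(S_J))\le p:=CH^{-2-c}.$$
If $\xi_n=1$, then $\Gamma(D_n)$ crosses some $S_J$ outwards. By (3.2), the event $\mathcal P(S_J)$ then occurs, apart from an event of probability $o(1)$.

Condition on $\mathcal F_{n-1}$ and on the phases. Let $Q_J$ be the rectangle outside $D_{n-1}$ with base $J$ and height $2Hw_n$. It contains the cavity, and $S_J$ is at positive distance from its boundary. List the intervals as $J_1,J_2,\dots$ in the order in which the unstopped invasion first enters the rectangles $Q_J$.

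To cross $S_{J_i}$ before leaving $D_n$, the invasion must make each of its first entries into $Q_{J_1},\dots,Q_{J_i}$ within distance $\delta$ of the corresponding mouth. The positions of the mouths are independent of each other and of the invasion. So each of these $i$ requirements has conditional probability at most $5/(10H)$.

At the first entry into $Q_{J_i}$, no label in $S_{J_i}$ has been examined. Hence $\mathcal P(S_{J_i})$ still has conditional probability at most $p$. We conclude that
$$E[\xi_n\mid\mathcal F_{n-1}]\le p\sum_{i\ge1}(2H)^{-i}+e_n\le a+e_n,\qquad a:=CH^{-3-c},\tag{3.5}$$
where $e_n\ge0$ and $Ee_n\to0$ as $\delta\to0$.

**Comparison.** Fix $H$ so large that $a<b$, and choose $\beta\in(a,b)$. The martingale
$$\sum_{n\le N}\big(\xi_n-E[\xi_n\mid\mathcal F_{n-1}]\big)$$
has variance at most $N$, and so does its Brownian counterpart. By (3.4), (3.5) and Chebyshev's inequality,
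$$\overline P\Big(\sum_{n\le N}\xi_n\ge\beta N-\sqrt N\Big)\le\frac CN,\qquad
P\Big(\sum_{n\le N}\xi'_n\le\beta N+\sqrt N\Big)\le\frac CN.\tag{3.6}$$
Define the open set
$$A_N:=\{x:\operatorname{dist}(x,F_n)<w_n\text{ for at least }\beta N\text{ values of }n\le N\}.$$
Let $\omega_D$ be the harmonic measure of $D$ seen from $0$. Apply (b) and (c) for $n>\sqrt N$, together with (3.6). Averaging over the domain, we get
$$\overline P(X(D)\in A_N)\le C/N,\qquad E\,\omega_D(A_N^c)\le C/N.\tag{3.7}$$

Choose a subsequence of meshes along which $X(D_n)$ converges in law for each of the countably many possible polygons $D_n$. By (b), $X(D)$ then converges in law for every possible $D$. Call the limit $\nu_D$. Since $A_N$ is open, (3.7) and Fatou's lemma give $E\,\nu_D(A_N)\le C/N$.

Put $A:=\liminf_{m\to\infty}A_{m^2}$. By the Borel–Cantelli lemma, almost every $D$ satisfies $\nu_D(A)=0$ and $\omega_D(A)=1$. Any such $D$ proves the theorem. ∎

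*Proof of Corollary 1.6.* Run Prim's algorithm from $0$ in the wired graph. Until it reaches the boundary vertex, it coincides with the invasion. The branch from $0$ to the boundary is therefore $\Gamma_\delta(D)$, and its endpoint is $X_\delta(D)$. Apply Theorem 1.1 with $Y=\Gamma$ and with $Y=\{X\}$. ∎
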